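\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\dd}{{\mathfrak d}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\alg}{{\rm alg}}
\newcommand{\qtq}[1]{\quad\mbox{#1}\quad}
\newcommand{\tsum}{{\textstyle\sum}}

\begin{document}

\title{Continuous rational maps to rational varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{defn}\label{regulous.defn}
Let $X\subset \R^N$ be a real algebraic set. A function $\phi:X\to \R$ is
{\it regulous} if it is continuous and $X$ is a finite union of Zariski locally
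closed subsets on each of which $\phi$ is regular \cite{fhmm}.
For instance, $x_1^3/(x_1^2+x_2^2)$ is regulous on $\R^2$.
If $X$ is nonsingular, the regulous functions are exactly the rational functions
that extend continuously to $X$ \cite{kn}.
\end{defn}

These functions appear when one tries to replace a continuous solution of an
algebraic equation by a solution given by algebraic formulas.
For linear equations, Koll\'ar proved that continuous solvability over $\C$ is an
algebraic condition \cite{kol}. Over $\R$, Fefferman and Koll\'ar proved that a
continuous solution, if there is one, can be chosen semialgebraic \cite{fk}.
It cannot always be chosen regulous. As Koll\'ar and Nowak observed \cite{kn},
$$
x_1^3x_2\cdot y_1+\bigl(x_1^3-(1+x_3^2)x_2^3\bigr)\cdot y_2=x_1^4
\eqno{(\ref{regulous.defn}.1)}
$$
has continuous solutions $(y_1,y_2)$ on $\R^3$, but all of them satisfy
$y_1=\sqrt[3]{1+x_3^2}$ along the $x_3$-axis.

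We study nonlinear equations $F_1(y)=\cdots=F_s(y)=0$ that define a compact
nonsingular variety $Y\subset \R^m$. A continuous solution on $X$ is a continuous
map $f:X\to Y$, and we ask whether $f$ is a uniform limit of regulous solutions.
Assume that $X$ is compact and nonsingular and that $Y$ is rational or, more
generally, retract rational. We obtain the following answer.
\begin{itemize}
\item The map $f$ is a uniform limit of regulous maps iff its graph is homologous,
modulo 2, to an algebraic cycle on $X\times Y$ (\ref{main.thm}).
There is also a criterion for singular $X$.

\item If regulous approximations exist, they can be chosen of class $C^k$ for any
finite $k$.

\item In particular, $f:X\to S^n$ is a limit of regulous maps iff the pull-back of
the generator of $H^n(S^n,\Z/2)$ is an algebraic class (\ref{sphere.cor}).
All continuous maps between products of spheres and Grassmannians are limits of
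regulous maps (\ref{dense.cor}).
\end{itemize}

The problem goes back to Kucharz \cite{kuc09}; see \cite{kk-icm} for a survey.
Most of the earlier work is about spheres as targets. Regulous maps $X\to S^n$ were
known to be dense if $X$ is a sphere or $\dim X\leq n$ \cite{kuc14}, and there were
sufficient conditions for $n=2,4$ and for certain products \cite{kk16}.
The main method there is to make a fiber of $f$ algebraic. This leads to the
narrower class of {\it nice} maps, for which Kucharz and Kurdyka conjectured a
cohomological criterion \cite[Conj.A]{kk16}. There are further obstructions to
making submanifolds algebraic \cite{ban26}, and we do not claim that our maps are
nice.

For general targets, the closest results are those of Bochnak and Kucharz
\cite{bk}, Kucharz \cite{kuc24} and Banecki \cite{ban-sw}. For various classes of
targets they show that a map can be approximated by regular (or by regulous $C^k$)
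maps once it is homotopic to such a map. They leave open which homotopy classes
these are. Theorem \ref{main.thm} settles this for regulous maps.

The proof has two parts. A standard bordism argument approximates $f$ by a map that
is rational in $x$ and in one algebraic function $\theta(x)$ of odd degree, much
like the cube root above. The new part is the removal of $\theta$.
Since $Y$ is retract rational, $\theta$ can be replaced by a rational
approximation, except along a hypersurface where its exact value is needed.
In (\ref{regulous.defn}.1) the exact value is needed along a fixed subvariety, but
here the hypersurface can be moved. We move it to a position where $\theta$
becomes regulous on it (\ref{moving.prop}). General position is not enough, since
trouble remains at the points where the hypersurface meets its complex branches.
These points are moved first, by an induction on the codimension.

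\subsection*{Regulous functions}{\ }

\begin{say}[Conventions]\label{conv.say}
A {\it variety} is an affine real algebraic variety in the sense of \cite{bcr}, and
$\RR(X)$ is its ring of regular functions. Nonsingular varieties are pure
dimensional. Topological terms refer to the Euclidean topology unless we say
Zariski.

A set is {\it constructible} if it is a finite union of Zariski locally closed
sets. A map on a constructible set is {\it stratified} if these pieces can be chosen
so that the map is regular on each of them. Thus regulous means stratified and
continuous. Composites of stratified maps are stratified, and preimages of
constructible sets are constructible.

We use two facts from \cite[Sec.2.6]{bcr}.
\begin{enumerate}
\item A continuous semialgebraic function on a closed semialgebraic subset of
$\R^N$ is bounded by a polynomial, and extends to a continuous semialgebraic
function on $\R^N$.
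\item (\L ojasiewicz inequality) If $\phi,\psi$ are continuous semialgebraic
functions on a compact set and $\psi^{-1}(0)\subset \phi^{-1}(0)$, then
$|\phi|^a\leq C|\psi|$ for some $a,C>0$.
\end{enumerate}
\end{say}

The next three lemmas are essentially known; compare \cite{kn, fhmm}. We prove the
versions that we need.

\begin{lem}\label{parity.lem}
If a regular map $\phi$ is injective on a constructible set $W$, then $\phi(W)$ is
constructible.
\end{lem}

Proof. We use induction on $\dim W$ and may assume that $W$ is an irreducible
variety. Let $V$ be the Zariski closure of $\phi(W)$. Then $\dim V=\dim W$, so
$\R(W)=\R(V)[t]/(G)$ for a monic polynomial $G$ of some degree $d$.
For $x$ in a Zariski dense open set $V^0\subset V$, the polynomial $G(x,t)$ has $d$
distinct complex roots, and the real ones correspond to the points of
$\phi^{-1}(x)$. Their number is congruent to $d$ modulo 2, is at most 1, and equals
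1 for some $x\in V^0$. Hence $V^0\subset \phi(W)$, and induction applies to
$W\setminus\phi^{-1}(V^0)$. \qed

\begin{lem}[Cut-off]\label{cutoff.lem}
Let $U$ be a variety and $V\subset U$ the zero set of $\psi\in \RR(U)$.
Let $O\subset U\times \R^m$ be an open semialgebraic set whose fibers $O_x$ are
convex and contain $0$. Let $d:U\to \R^m$ be continuous and semialgebraic, with
$d(x)\in O_x$ for $x\in V$. Then there is a positive $\mu\in \RR(U)$ such that
$\chi:=1/(1+\mu\psi^2)$ satisfies $\chi(x)d(x)\in O_x$ for every $x\in U$.
\end{lem}

Proof. Embed $U$ as a closed subset of an affine space. Let $\beta(x)>0$ be the
minimum of $1$ and the distance from $(x,0)$ to $(U\times \R^m)\setminus O$.
The set $W:=\{x:d(x)\notin O_x\}$ is closed and disjoint from $V$.
By (\ref{conv.say}.1) there is a positive polynomial $\mu$ with
$\mu>|d|/(\beta\psi^2)$ on $W$. Then $|\chi d|<\beta$ on $W$.
Outside $W$ the claim follows from convexity. \qed

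\begin{lem}[Extension]\label{ext.lem}
Let $X$ be a variety, $S\subset X$ a closed constructible set and
$\phi:S\to (-\epsilon,\epsilon)$ a continuous stratified function. Then $\phi$
extends to a regulous function $X\to (-\epsilon,\epsilon)$.
\end{lem}

Proof. We use induction on $\dim S$, starting with $S=\emptyset$. Let $V$ be the
Zariski closure of $S$. Choose an algebraic set $Z\subset V$ of smaller dimension
such that $V\setminus Z\subset S$ and $\phi$ is regular on $V\setminus Z$.
By induction, $\phi|_{S\cap Z}$ has a regulous extension
$\lambda_0:X\to(-\epsilon,\epsilon)$. Let $b$ be a regular extension of
$\phi|_{V\setminus Z}$ to $U:=X\setminus Z$ and set $d:=b-\lambda_0$.

The function that equals $|\phi-\lambda_0|$ on $S$ and $0$ on $Z$ is continuous on
$V=S\cup Z$, since $S$ and $Z$ are closed. Extend it to a nonnegative continuous
semialgebraic function on $X$ and add the square of an equation of $Z$.
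The resulting function $\beta$ vanishes exactly on $Z$, and $|d|<\beta$ on
$V\setminus Z$. Apply (\ref{cutoff.lem}) to $V\setminus Z\subset U$ with
$$
O_x:=\bigl\{t\in \R: |t|<\beta(x),\ |\lambda_0(x)+t|<\epsilon\bigr\}.
$$
The required extension is $\lambda_0+\chi d$ on $U$ and $\lambda_0$ on $Z$.
It is continuous along $Z$ because $|\chi d|<\beta$. \qed

\subsection*{Rational retractions}{\ }

\begin{defn}\label{retract.defn}
An irreducible variety $Y\subset \R^m$ is {\it retract rational} if its identity
map factors, as a rational map, through an affine space. Rational varieties have
this property. Equivalently, there is a {\it rational retraction} $r=p/q$ onto $Y$.
By this we mean polynomial maps $p:\R^m\to \R^m$ and $q:\R^m\to \R$, with
$q|_Y\neq 0$, such that
$$
r(w)\in Y \mbox{ whenever } q(w)\neq 0,
\qtq{and} p(y)=q(y)\,y \mbox{ for } y\in Y.
$$
We use the following theorem of Banecki \cite{ban-unif}; see also
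\cite[Thm.1.2]{ban-hom}.
\begin{enumerate}
\item If $Y$ is nonsingular and retract rational, then for every $y\in Y$ there is
a rational retraction with $q(y)\neq 0$.
\end{enumerate}
(For spheres, Grassmannians and their products this is clear, since they are
covered by Zariski open copies of affine space.)
\end{defn}

For the rest of this section $Y\subset \R^m$ is compact, nonsingular and retract
rational, and $F_1,\dots,F_s$ generate the ideal of polynomials vanishing on $Y$.

In general no single rational retraction is regular along all of $Y$. This can be
repaired if the retraction is allowed to depend on a nearby point of $Y$. The
result is a form of the sprays of \cite{ban-sw}, and the rescaling by powers of $q$
in the proof goes back to Gromov \cite{gro}.

\begin{prop}\label{rho.prop}
There are $\delta>0$ and rational maps $c_i:\R^m\times \R^m\dashrightarrow \R^m$,
regular at every point $(y,w)$ with $|w-y|\leq \delta$, such that
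$$
\rho(y,w):=w+\tsum_i\, c_i(y,w)F_i(w)
$$
lies in $Y$ whenever $y\in Y$ and $|w-y|\leq \delta$.
\end{prop}

Note that $\rho(y,w)=w$ if $w\in Y$.
\medskip

Proof. Let $A$ be the ring of rational functions on $Y\times \R^m$ that are regular
along the diagonal $\Delta=\{w=y\}$. It is Noetherian. Let $\dd\subset A$ be the
ideal of $\Delta$; the elements of $1+\dd$ are units.
Set $J:=(F_1(w),\dots,F_s(w))$ and let $Y(A)\subset A^m$ be the set of solutions of
the $F_i$. By (\ref{retract.defn}.1) there are rational retractions $p_j/q_j$,
$1\leq j\leq l$, such that the $q_j$ have no common zero on $Y$.
Put $I_j:=(q_{j+1}(w),\dots,q_l(w))$, so $I_0=A$ and $I_l=0$.
We prove the following by induction on $j$.
\medskip

{\it Claim \ref{rho.prop}.1.} For every $n\geq 1$ there is a $z\in Y(A)$ that is
congruent to $w$ both modulo $\dd$ and modulo $J+I_j^n$.
\medskip

For $j=0$ take $z=y$. For $j\geq 1$ write $p=p_j$, $q=q_j$ and
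$\bar A:=A/(J+I_j^n)$. Let $\kappa\in \bar A$ be the image of $q(w)$.
Choose $M\geq 2$ such that $\kappa^{M-1}$ and $\kappa^M$ have the same annihilator
in $\bar A$. By the Artin--Rees lemma,
$\kappa^{M'}\bar A\cap \dd\bar A\subset \kappa^M\dd\bar A$ for $M'\gg 1$.
The claim for $j-1$, with exponent $n+M'$, thus gives a $z\in Y(A)$ such that
$z\equiv w$ modulo $\dd$ and the image of $w-z$ lies in $\kappa^M\dd \bar A^m$.
Then $q(z)$ is a unit multiple of $\kappa$ in $\bar A$. Hence there is an
$a\in \dd A^m$ such that $u:=z+q(z)^Ma$ has the same image in $\bar A^m$ as $w$.

Since $p(z)=q(z)z$, Taylor expansion gives
$$
q(u)=q(z)\bigl(1+q(z)^{M-1}\alpha\bigr),\qquad
p(u)=q(z)\bigl(z+q(z)^{M-1}\beta\bigr)
$$
with $\alpha\in \dd$ and $\beta\in \dd A^m$. Set
$$
z':=\frac{z+q(z)^{M-1}\beta}{1+q(z)^{M-1}\alpha}\in A^m.
$$
At points where $q(z)\neq 0$ this equals $p(u)/q(u)$, and where $q(z)=0$ it equals
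$z$. So $z'\in Y(A)$, and $z'\equiv z$ modulo $q(z)^{M-1}\dd$.
In $\bar A^m$ we have $\kappa z'=p(w)=\kappa w$. Thus $z'-w$ is killed by $\kappa$
and divisible by $\kappa^{M-1}$, so it is zero by the choice of $M$.
This proves the claim.

For $j=l$ we get $z=w+\sum c_iF_i(w)\in Y(A)$. Write $c_i=a_i/b$ with polynomials
$a_i,b$, where $b$ has no zeros on $\Delta$. As $Y$ is compact, there is a
$\delta>0$ such that $b(y,w)\neq 0$ for $y\in Y$ and $|w-y|\leq\delta$.
Finally extend $c_i$ to $\R^m\times \R^m$ as
$a_ib/\bigl(b^2+\sum_j F_j(y)^2\bigr)$. \qed
\medskip

The next result reduces regulous approximation to a question about rational maps,
with no continuity required. The proof follows the dimension induction of
\cite{kol}: first solve the problem on a smaller subvariety, extend the solution,
then correct it on the open stratum. For maps to Grassmannians, a reduction to
subvarieties is given in \cite{kk-vb}.

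\begin{prop}\label{glue.prop}
Let $X\subset \R^N$ be a compact variety and $f:X\to Y$ a continuous map. Assume
that for every irreducible algebraic set $V\subset X$ and every $\eta>0$ there are a
Zariski dense open set $V^0\subset V$ and a regular map $g:V^0\to Y$ with
$|g-f|<\eta$ on all of $V^0$.

Then for every $k\geq 1$ and $\epsilon>0$ there is a regulous $C^k$ map
$v:\R^N\to \R^m$ such that $v(X)\subset Y$ and $|v-f|<\epsilon$ on $X$.
\end{prop}

Proof. We need a Newton iteration for $Y$. Let $J\subset \RR(\R^m)$ be generated by
the $F_i$. Since $Y$ is nonsingular, the gradient map $J/J^2\to \RR(Y)^m$ has a
left inverse. So there are $\nu_1,\dots,\nu_m\in J$ such that
$F\equiv \sum_j\nu_j\,\partial F/\partial w_j$ modulo $J^2$ for all $F\in J$.
The regular map ${\mathcal N}(w):=w-\nu(w)$ is the identity on $Y$, and
$F_i\circ {\mathcal N}\in J^2$ by Taylor's formula.

We prove the assertion with $X$ replaced by any algebraic set $V\subset X$, by
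induction on $\dim V$. The case $V=\emptyset$ is clear.
Fix $0<\eta\leq \min(\epsilon,\delta/4)$, to be specified later, and a polynomial
map $b:\R^N\to \R^m$ with $|b-f|<\eta$ on $X$. Applying the assumption to the
components of $V$, we get an algebraic set $Z\subset V$ of smaller dimension and a
regular map $g:V\setminus Z\to Y$ with $|g-f|<\eta$.
Extend $g-b$ to a regular map on $\R^N\setminus Z$ and cut it off by
(\ref{cutoff.lem}). This gives a regular extension $G:\R^N\setminus Z\to \R^m$ of
$g$ with $|G-b|<2\eta$. By (\ref{conv.say}.2) there is an integer $a\geq 1$ such
that the derivatives of $G$ of order $\leq k$ are $O\bigl(\dist(x,Z)^{-a}\bigr)$
near $Z$. Set $M:=ka+k+2$.

Let $R$ be the ring of regulous $C^k$ functions on $\R^N$ and $I\subset R$ the
ideal of those vanishing on $Z$. By induction there is a $u_0\in R^m$ with
$u_0(Z)\subset Y$ and $|u_0-f|<\eta$ on $Z$. Then $F_i(u_0)\in I$.
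Composing $u_0$ with a high iterate of ${\mathcal N}$ we get $u_1\in R^m$ with
$u_1=u_0$ on $Z$ and $F_i(u_1)\in I^M$. Now apply (\ref{cutoff.lem}) to $u_1-b$,
taking for $\psi$ the $M$th power of an equation of $Z$. The map
$u:=b+\chi\cdot(u_1-b)$ is congruent to $u_1$ modulo $I^M$, and we have
$$
u=u_0 \mbox{ on } Z,\qquad F_i(u)\in I^M,\qquad |u-b|<2\eta \mbox{ on } \R^N.
$$
Since $|u-G|<\delta$, we can define
$$
v:=\rho(G,u)=u+\tsum_i\, c_i(G,u)F_i(u) \mbox{ on } \R^N\setminus Z,
\qquad v:=u \mbox{ on } Z.
$$
This map is stratified, it is $C^k$ outside $Z$, and $v(V)\subset Y$.
On $Z$ we have $|v-f|<\eta$. On $V\setminus Z$ we have $v=\rho(g,u)$ with
$|u-g|<4\eta$. As $Y$ is compact and $\rho(y,y)=y$, we get $|v-f|<\epsilon$ on $V$
if $\eta$ was chosen small enough.

It remains to check differentiability along $Z$. Near $Z$, the derivatives of
$c_i(G,u)$ of order $\leq k$ are $O\bigl(\dist(x,Z)^{-ka}\bigr)$ by the chain rule.
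Every element of $I$ is $O\bigl(\dist(x,Z)\bigr)$, so the derivatives of $F_i(u)$
of order $\leq k$ are $O\bigl(\dist(x,Z)^{M-k}\bigr)$. Thus all derivatives of
$v-u$ of order $\leq k$ are $O\bigl(\dist(x,Z)^2\bigr)$. Hence $v-u$ is $C^k$ on
$\R^N$. \qed

\subsection*{Odd roots}{\ }

\begin{defn}\label{odd.defn}
Let $X$ be a compact variety. An {\it odd root} on $X$ is a continuous function
$\theta:X\to \R$ such that
\begin{enumerate}
\item the graph of $\theta$ is constructible, and
\item there is a monic $P\in \RR(X)[t]$ such that $\theta(x)$ is a simple root of
$P(x,t)$ for every $x\in X$.
\end{enumerate}
An example is the cube root of a positive regular function.
Odd roots pull back to odd roots under regular maps of compact varieties.

Given $\theta$, we call a set $S\subset X$ {\it split} if it is closed and
constructible and $\theta|_S$ is stratified.
\end{defn}

Odd roots come from regular maps whose inverse is smooth but not regular.

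\begin{lem}\label{primitive.lem}
Let $\pi:X'\to X$ be a regular map of compact nonsingular varieties that is a
diffeomorphism, with $X$ irreducible. Then $X'$ is irreducible, and there is an odd
root $\theta$ on $X$ with the following property. For every $\phi\in \RR(X')$ there
is a rational function $\tilde\phi$ on $X\times \R$, regular along the graph of
$\theta$, such that $\phi(\pi^{-1}(x))=\tilde\phi(x,\theta(x))$.
\end{lem}

Proof. By (\ref{parity.lem}), the image of each irreducible component of $X'$
contains a Zariski dense open subset of $X$. The components are disjoint and $\pi$
is injective, so there is only one.

Set $R:=\RR(X)$, $K:=\R(X)$ and $L:=\R(X')$. Let $B\subset \RR(X')$ be the integral
closure of $R$ in $L$; it is a finite $R$-module. For $z\in X'$, the local ring
$\OO_{X',z}$ is \'etale over $\OO_{X,\pi(z)}$, hence it is a localization of $B$ by
Zariski's main theorem.

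Let $\Sigma$ be the set of $\R$-algebra homomorphisms $B\to \C$ whose restriction
to $R$ is evaluation at a point of $X$. A choice of $n$ generators of $B$
identifies $\Sigma$ with a compact subset of $X\times \C^n$, with finite fibers
$\Sigma_x$. It contains $X'$ as a closed subset. Since $B$ is unramified over $R$
at the points of $X'$, the inverse function theorem shows that $X'$ is also open in
$\Sigma$.

For each $x\in X$, the Chinese remainder theorem gives an element of $B$ that is
$0$ at $\pi^{-1}(x)$ and $1$ at the other points of $\Sigma_x$. Over a neighborhood
of $x$, it is within $\frac14$ of $0$ on $X'$ and within $\frac14$ of $1$ on
$\Sigma\setminus X'$. Combine finitely many such elements, using polynomial
approximations to a partition of unity on $X$. We get a $\theta\in B$ such that
$$
|\theta|<\tfrac13 \mbox{ on } X'
\qtq{and} |\theta-1|<\tfrac13 \mbox{ on } \Sigma\setminus X'.
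$$
Let $P\in R[t]$ be the characteristic polynomial of $\theta$ for $L/K$. For $x$ in
a dense subset of $X$ we have $P(x,t)=\prod_{z\in \Sigma_x}(t-\theta(z))$.
By continuity, for every $x\in X$ the polynomial $P(x,t)$ has exactly one root in
$|t|<\frac12$, counted with multiplicity. So $\theta\circ\pi^{-1}$, which we again
denote by $\theta$, is a simple root. Its graph is the image of $X'$ under an
injective regular map, hence is constructible by (\ref{parity.lem}).

As $P$ has a simple root and is a power of the minimal polynomial, $L=K(\theta)$.
Therefore $P_t(\theta)B\subset R[\theta]$, where $P_t:=\partial P/\partial t$.
Since $P_t(\theta)$ has no zeros on $X'$, each $\OO_{X',z}$ is a localization of
$R[\theta]$. Thus any $\phi\in \RR(X')$ can be written in finitely many ways as
$a_j(x,\theta)/b_j(x,\theta)$, where $a_j,b_j\in R[t]$ and the $b_j$ have no common
zero on the graph. Take $\tilde\phi:=\sum a_jb_j/\sum b_j^2$. \qed
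\medskip

For the rest of this section we fix a compact variety $X$, an odd root $\theta$ and
a polynomial $P$ as in (\ref{odd.defn}.2). Regulous functions approximate $\theta$
to any order along a split set.

\begin{lem}\label{newton.lem}
Let $\beta\geq 0$ be a continuous semialgebraic function on $X$ whose zero set is
contained in a split set $S$. Then there is a regulous function $\lambda$ such that
$|\lambda-\theta|\leq \beta$ on $X$.
\end{lem}

Proof. Since $X$ is compact and $\theta$ is a simple root, there is a $C>0$ with the
following property. If $C|t-\theta(x)|\leq \frac12$, then $P_t(x,t)\neq 0$ and
$$
\bigl|t-P(x,t)/P_t(x,t)-\theta(x)\bigr|\leq C|t-\theta(x)|^2.
$$
Take a polynomial $b$ with $|\theta-b|<1/(4C)$ and apply (\ref{ext.lem}) to
$(\theta-b)|_S$. This gives a regulous $\lambda_0$ that equals $\theta$ on $S$ and
such that $E:=C|\lambda_0-\theta|\leq\frac12$ on $X$. The functions
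$$
\lambda_{j+1}:=\lambda_j-P(x,\lambda_j)/P_t(x,\lambda_j)
$$
are regulous and $C|\lambda_j-\theta|\leq E^{2^j}$. By (\ref{conv.say}.2),
$E^a\leq C'\beta$ for some $a,C'>0$. So for $j\gg 1$ we get
$C|\lambda_j-\theta|\leq 2^{a-2^j}C'\beta\leq C\beta$. \qed
\medskip

The following moving lemma is the key step. It is applied to hypersurfaces that do
not depend on $t$, but the induction needs the general form.

\begin{prop}\label{moving.prop}
Let $T\subset X\times \R\times \R^n$ be an algebraic set, with coordinates
$(x,t,v)$, and put $T_x:=\{v:(x,\theta(x),v)\in T\}$. Assume that $T$ is contained
in the zero set of some $h\in \RR(X)[t,v]$ such that
$$
h(x,t,\,\cdot\,)\in \C[v] \mbox{ is nonzero for all $x\in X$ and $t\in \C$.}
\eqno{(\ref{moving.prop}.1)}
$$
Then every continuous map $\Phi_0:X\to \R^n$ is a uniform limit of regulous maps
$\Phi$ for which $\{x\in X:\Phi(x)\in T_x\}$ is split.
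\end{prop}

Proof. Let $c$ be the minimum of the codimensions of the sets $T_x\subset \R^n$,
where the empty set has codimension $\infty$. We use descending induction on $c$,
for all $n$ at once.

If $c>\dim X$, let $\Phi_1$ be a polynomial approximation of $\Phi_0$. The
semialgebraic set $\{(x,a):\Phi_1(x)+a\in T_x\}$ has dimension $<n$. So there are
arbitrarily small $a\in \R^n$ such that $\Phi:=\Phi_1+a$ misses every $T_x$.

Now assume that $c\leq \dim X$. We look for a map of the form $v+\theta e$, where
$v,e:X\to \R^n$ are regulous. This is the familiar way of making a primitive
element.

{\it Step 1: The points that have to be moved first.}
The polynomial
$$
Q(x,t,t'):=\frac{P(x,t')-P(x,t)}{t'-t}
$$
is monic in $t'$. Hence the product of $h(x,t',v+t'e)$ over the roots $t'$ of $Q$ is
an element $D(x,t,v,e)$ of $\RR(X)[t,v,e]$. Define
$$
T^*:=\bigl\{(x,t,v,e): (x,t,v+te)\in T,\ D(x,t,v,e)=0\bigr\}
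\subset X\times \R\times \R^{2n}.
$$
The polynomial $h(x,t,v+te)$ vanishes on $T^*$ and satisfies (\ref{moving.prop}.1)
as a polynomial in $(v,e)$.

Fix $x$, write $\theta=\theta(x)$ and use $u:=v+\theta e$ and $e$ as coordinates on
$\R^{2n}$. The roots of $Q(x,\theta,t')$ are the other roots $t_2,\dots,t_d\in \C$
of $P(x,t)$. None of them equals $\theta$, since $\theta$ is simple. The set
$T^*_x$ is given by
$$
u\in T_x \qtq{and} \textstyle{\prod_{j=2}^d}\, h\bigl(x,t_j,u+(t_j-\theta)e\bigr)=0.
$$
For each $u$, the product is a nonzero polynomial in $e$ by (\ref{moving.prop}.1).
Thus $T^*_x$ has codimension $\geq c+1$. By induction, there are regulous maps
$(v,e)$, as close to $(\Phi_0,0)$ as we like, such that
$$
S^*:=\bigl\{x:(v(x),e(x))\in T^*_x\bigr\}
$$
is split. We may assume that $|e|\leq 1$.

{\it Step 2: A solution that involves $\theta$.}
Set $\Psi:=v+\theta e$, which is close to $\Phi_0$, and
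$S:=\{x:\Psi(x)\in T_x\}\supset S^*$. We claim that $S$ is split.
It is closed. It is the projection of a constructible subset of the graph of
$\theta$, so it is constructible by (\ref{parity.lem}).

Let $x\in S\setminus S^*$. Then $\theta(x)$ is a root of both
$$
P(x,t) \qtq{and} h\bigl(x,t,v(x)+te(x)\bigr).
$$
They have no other common complex root, because $D(x,\theta(x),v(x),e(x))\neq 0$.
Their monic greatest common divisor is therefore $t-\theta(x)$. The coefficients of
the two polynomials are stratified functions of $x$, so Euclid's algorithm shows
that $\theta$ is stratified on $S\setminus S^*$. It is also stratified on $S^*$,
which proves the claim.

{\it Step 3: Removing $\theta$.}
Let $\beta(x)$ be the minimum of $1$ and the distance from
$(x,\theta(x),\Psi(x))$ to $T$. This is a continuous semialgebraic function with
zero set $S$. Given $0<\eta<1$, (\ref{newton.lem}) provides a regulous $\lambda$
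with $|\lambda-\theta|\leq \eta\beta$. The map $\Phi:=v+\lambda e$ is regulous and
$|\Phi-\Psi|\leq \eta\beta$. So $\Phi=\Psi$ on $S$, while $\Phi(x)\notin T_x$ for
$x\notin S$. Thus $\{x:\Phi(x)\in T_x\}=S$, which is split. \qed

\subsection*{The main theorem and its consequences}{\ }

\begin{say}[Algebraic classes]\label{classes.say}
Homology and cohomology have $\Z/2$ coefficients. Let $W$ be a compact nonsingular
variety. The {\it algebraic} classes $H_*^{\alg}(W)\subset H_*(W)$ are the sums of
fundamental classes of algebraic subsets. By resolution of singularities
\cite{hir}, they are spanned by the classes $\mu_*[M]$, where $M$ is a compact
nonsingular variety and $\mu:M\to W$ is regular. In particular, they are preserved
by regular maps. Their Poincar\'e duals form a subring
$H^*_{\alg}(W)\subset H^*(W)$, which contains the Stiefel--Whitney classes of $W$
and is preserved under pull-back by regular maps. See \cite{bh, bcr, ak}.

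For a continuous map $f:X\to Y$ of compact nonsingular varieties, the {\it graph
class} is $\Gamma(f):=({\rm id},f)_*[X]\in H_*(X\times Y)$. It is Poincar\'e dual to
$$
\tsum_i\, f^*e_i\times e_i^{\vee},
\eqno{(\ref{classes.say}.1)}
$$
where $\{e_i\}$ and $\{e_i^{\vee}\}$ are dual bases of $H^*(Y)$.
\end{say}

\begin{thm}\label{main.thm}
Let $X\subset \R^N$ be a compact variety, $Y\subset \R^m$ a compact, nonsingular,
retract rational variety, $f:X\to Y$ a continuous map and $k\geq 0$ an integer.
The following are equivalent.
\begin{enumerate}
\item $f$ is homotopic to a regulous map.
\item $f$ is a uniform limit of regulous maps $X\to Y$.
\item $f$ is a uniform limit of maps $X\to Y$ that extend to regulous $C^k$ maps
$\R^N\to \R^m$.
\item $\Gamma(f\circ\nu)$ is algebraic for every regular map $\nu:V\to X$ from a
compact nonsingular variety.
\end{enumerate}
If $X$ is nonsingular, these are also equivalent to
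\begin{enumerate}\setcounter{enumi}{4}
\item $\Gamma(f)$ is algebraic.
\end{enumerate}
If $X$ is nonsingular, $f$ is $C^k$ and these conditions hold, then $f$ is a limit
of regulous $C^k$ maps $X\to Y$ in the $C^k$ topology.
\end{thm}

The proof is in the next section. For nonsingular $X$, the class $\Gamma(f)$
depends only on the action of $f$ on homology modulo 2. So the finer homotopy
invariants of $f$, even the induced map of fundamental groups, give no further
obstruction. The condition is especially simple if all the homology of $X$ or of
$Y$ is algebraic.

\begin{cor}\label{hom.cor}
Let $X,Y,f$ be as in (\ref{main.thm}), with $X$ nonsingular.
\begin{enumerate}
\item If $H_*(Y)=H_*^{\alg}(Y)$, then $f$ is a limit of regulous maps iff
$f^*H^*(Y)\subset H^*_{\alg}(X)$.
\item If $H_*(X)=H_*^{\alg}(X)$, then $f$ is a limit of regulous maps iff
$f_*H_*(X)\subset H_*^{\alg}(Y)$.
\end{enumerate}
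\end{cor}

Proof. In case (1) the condition makes (\ref{classes.say}.1) algebraic. In case (2)
use instead that $\Gamma(f)=\sum_i b_i^{\vee}\times f_*b_i$ for dual bases of
$H_*(X)$. The converses follow from
$$
f^*e\cap [X]=(\pr_X)_*\bigl(\pr_Y^*e\cap \Gamma(f)\bigr),\qquad
f_*\bigl(e'\cap [X]\bigr)=(\pr_Y)_*\bigl(\pr_X^*e'\cap \Gamma(f)\bigr),
$$
which hold for all $e\in H^*(Y)$ and $e'\in H^*(X)$. \qed
\medskip

Spheres, Grassmannians and their products are rational, and all their homology is
algebraic. This gives the following special cases.

\begin{cor}\label{sphere.cor}
Let $X$ be a compact nonsingular variety and $n\geq 1$. A continuous map
$f:X\to S^n$ is a uniform limit of regulous maps iff $f^*$ maps the generator of
$H^n(S^n,\Z/2)$ to an algebraic class. \qed
\end{cor}

\begin{cor}\label{dense.cor}
Let $X,Y$ be compact nonsingular varieties all of whose homology is algebraic, with
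$Y$ retract rational. For instance, both can be products of spheres and
Grassmannians. Then, for every finite $k$, the regulous $C^k$ maps are dense in
$C^k(X,Y)$. \qed
\end{cor}

We also get a statement about ordinary regular maps.

\begin{cor}\label{blowup.cor}
Let $X,Y,f$ be as in (\ref{main.thm}), with $X$ nonsingular. Then $\Gamma(f)$ is
algebraic iff there are a compact nonsingular variety $\tilde X$ and a birational
regular map $\sigma:\tilde X\to X$ such that $f\circ \sigma$ is homotopic to a
regular map.
\end{cor}

Proof. If $\Gamma(f)$ is algebraic, resolve the indeterminacies of a regulous map
homotopic to $f$. Conversely, $\sigma_*[\tilde X]=[X]$, so $\Gamma(f)$ is the image
of $\Gamma(f\circ\sigma)$. \qed

\begin{say}[On the assumptions]
The blow-ups in (\ref{blowup.cor}) are needed, since every regular map
$S^1\times S^1\to S^2$ is null-homotopic \cite[Sec.13.5]{bcr}.
Some rationality assumption on $Y$ is needed too. If $Y$ is a curve of positive
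genus, then every null-homotopic map $S^1\to Y$ has algebraic graph class, but all
regulous maps $S^1\to Y$ are constant.
On the other hand, the compactness of $Y$ is harmless. For noncompact $Y$, apply the
theorem to a nonsingular compactification $\bar Y$. Any map $X\to \bar Y$ that is
close enough to $f$ lands in $Y$.
\end{say}

\subsection*{Proof of Theorem \ref{main.thm}}{\ }

By (\ref{glue.prop}), the task is to approximate $f$ uniformly by rational maps on
each subvariety. We first do this on a variety $X'$ that is diffeomorphic to the
given one but has a larger function field. This step is a standard use of bordism
and works for any $Y$. Then we descend from $X'$ with the help of
(\ref{moving.prop}).

We need the Nash--Tognoli theorem for maps \cite[Thm.2.8.4]{ak}, \cite{bt}, which
says the following. Let $W$ be a compact nonsingular variety and $\mu:M\to W$ a
smooth map from a closed manifold. Assume that its unoriented bordism class is
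{\it algebraic}, that is, contains a regular map from a compact nonsingular
variety. Then there are a compact nonsingular variety $M'$, a diffeomorphism
$\phi:M\to M'$ and a regular map $\mu':M'\to W$ such that $\mu'\circ\phi$ is as
close to $\mu$ as we like in the $C^\infty$ topology.

\begin{lem}\label{bordism.lem}
Let $f:X\to Y$ be a continuous map of compact nonsingular varieties such that
$\Gamma(f)$ is algebraic. For every $\eta>0$ there are a compact nonsingular variety
$X'$ and regular maps $\pi:X'\to X$ and $y:X'\to Y$ such that $\pi$ is a
diffeomorphism and $|y-f\circ \pi|<\eta$.
\end{lem}

Proof. We may assume that $f$ is smooth. Set $W:=X\times Y$ and $n:=\dim X$. A map
$X\to X$ that is $C^1$-close to the identity is a diffeomorphism. So it suffices to
show that the bordism class $\gamma$ of $({\rm id},f):X\to W$ is algebraic.

For a bordism class $\alpha=[\mu:M\to W]$ and a monomial $w_I$ in the
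Stiefel--Whitney classes, put
$w_I(\alpha):=\mu_*\bigl(w_I(M)\cap [M]\bigr)\in H_*(W)$. This is algebraic if
$\alpha$ is. It is also algebraic for $\alpha=\gamma$, since
$w_I(\gamma)=\pr_X^*w_I(X)\cap \Gamma(f)$.

Extend a homogeneous basis of $H_*^{\alg}(W)$ to one of $H_*(W)$. Represent its
members by maps $\mu_j:M_j\to W$ from closed manifolds, taking $\mu_j$ regular for
the algebraic members. By \cite[Sec.17]{cf}, the $\mu_j$ form a basis of the
bordism of $W$ over the unoriented bordism ring. Thus
$\gamma=\sum_j [N_j\times M_j\to W]$, and the $N_j$ can be taken to be nonsingular
varieties by \cite{mil}. Let $\gamma'$ be the part of this sum that belongs to the
remaining, non-algebraic members. Then $\gamma-\gamma'$ is algebraic, hence so is
every $w_I(\gamma')$.

Suppose that $\gamma'\neq 0$. Let $e$ be the largest dimension of an $M_j$ in
$\gamma'$ for which $N_j$ is not a boundary. If $w_I$ has degree $n-e$, then
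$$
w_I(\gamma')=\tsum_{\dim M_j=e}\ \bigl\langle w_I(N_j),[N_j]\bigr\rangle\cdot
(\mu_j)_*[M_j],
$$
with the sum over non-algebraic members. This class is algebraic, so all the
coefficients vanish. By Thom's theorem these $N_j$ are boundaries, a contradiction.
\qed

\begin{prop}\label{descent.prop}
Let $\pi:X'\to X$ be a regular map of compact nonsingular varieties that is a
diffeomorphism, with $X$ irreducible. Let $Y\subset \R^m$ be compact, nonsingular
and retract rational, and let $y:X'\to Y$ be regular. Then for every $\epsilon>0$
there are a Zariski dense open set $X^0\subset X$ and a regular map $g:X^0\to Y$
such that $|g-y\circ \pi^{-1}|<\epsilon$ on all of $X^0$.
\end{prop}

Proof. Write $y(x)$ for $y(\pi^{-1}(x))$. By (\ref{primitive.lem}) there is an odd
root $\theta$ such that $y(x)=\tilde y(x,\theta(x))$, where
$\tilde y:X\times \R\dashrightarrow \R^m$ is regular along the graph of $\theta$.
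Fix one rational retraction $r=p/q$ onto $Y$. The plan is to perturb $y$ until
$\{x:q(y(x))=0\}$ lies in a split set, replace $\theta$ by a regulous function, and
return to $Y$ by $r$.

{\it Step 1: A family of perturbations.}
With $\rho$ and $\delta$ as in (\ref{rho.prop}), set $s(y,v):=\rho(y,y+v)$.
This map is regular at all points with $|v|\leq\delta$. For $y\in Y$ and
$|v|\leq \delta$ we have $s(y,v)\in Y$, and $s(y,v)=y+v$ if $y+v\in Y$.
Write $q\circ s=a/b$, where $a,b$ are polynomials and $b\neq 0$ for
$|v|\leq\delta$. As $Y$ is nonsingular and irreducible, $q$ does not vanish on any
nonempty open subset of $Y$. Hence $a(y,\,\cdot\,)$ is a nonzero polynomial for every
$y\in Y$.

{\it Step 2: An equation defined over $X$.}
Set $K:=\R(X)$ and $L:=\R(X')$. View $a(y,v)$ as an element of $L[v]$ and let
$n(v)=\sum n_\alpha v^\alpha\in K[v]$ be its norm. It is nonzero, and divisible by
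$a(y,v)$ in $L[v]$. By \cite{hir} there are a compact nonsingular variety $\tilde X$
and a birational regular map $\tilde X\to X$ such that the $n_\alpha$ define a
regular map from $\tilde X$ to projective space. We pull back $\theta$, $y$ and
$\tilde y$ to $\tilde X$, keeping the notation. The polynomial
$$
h:=n^2\big/\tsum_\alpha n_\alpha^2
$$
lies in $\RR(\tilde X)[v]$, and $h(x,\,\cdot\,)\neq 0$ for every $x\in \tilde X$.

For $x$ in a dense subset of $\tilde X$, the polynomial $a(y(x),\,\cdot\,)$ divides
$h(x,\,\cdot\,)$. We claim that this holds for every $x$. Indeed, multiplication by
$a(y(x),\,\cdot\,)$ on the polynomials of degree $\leq \deg h$ is injective for every
$x$ by Step 1, so its image varies continuously with $x$.

{\it Step 3: Moving.}
Apply (\ref{moving.prop}) on $\tilde X$, with $T=\{h=0\}$ and $\Phi_0=0$. We get an
arbitrarily small regulous map $\Phi:\tilde X\to \R^m$ such that
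$S:=\{x:h(x,\Phi(x))=0\}$ is split. For $t$ near $\theta(x)$ define
$$
w(x,t):=s\bigl(\tilde y(x,t),\Phi(x)\bigr),\qtq{and set}
y_1(x):=w(x,\theta(x)).
$$
Then $y_1$ is a continuous semialgebraic map to $Y$, and $|y_1-y|<\epsilon/2$ if
$\Phi$ is small. Put $\kappa:=q\circ y_1$. If $\kappa(x)=0$ then
$a(y(x),\Phi(x))=0$, so $x\in S$ by Step 2.

{\it Step 4: Retracting.}
For $\eta>0$, (\ref{newton.lem}) gives a regulous function $\lambda$ with
$|\lambda-\theta|\leq \eta\kappa^2$. Let $C$ denote constants that do not depend on
$x$ or on $\eta$. Near the graph of $\theta$, the map $w$ is Lipschitz in $t$,
uniformly in $x$. So, for small $\eta$, the map $w_1(x):=w(x,\lambda(x))$ is defined
and regulous, and
$$
|w_1-y_1|\leq C\eta\kappa^2,\qquad
|q(w_1)-\kappa|\leq C\eta\kappa^2\leq \tfrac12|\kappa|.
$$
Thus $q(w_1)$ vanishes exactly where $\kappa$ does, and at such points
$w_1=y_1\in Y$. At all other points we use $p(y_1)=q(y_1)y_1$ to get
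$$
|r(w_1)-y_1|=\frac{|p(w_1)-q(w_1)y_1|}{|q(w_1)|}
\leq \frac{C|w_1-y_1|}{|\kappa|}\leq C\eta|\kappa|.
$$
Define $g:=r(w_1)$ where $q(w_1)\neq 0$ and $g:=w_1$ elsewhere. This is a stratified
map $\tilde X\to Y$, and $|g-y|<\epsilon$ if $\eta$ is small. It is regular on a
Zariski dense open subset of $\tilde X$ which, after shrinking, maps isomorphically
onto a Zariski open subset of $X$. \qed

\begin{say}[Proof of Theorem \ref{main.thm}]
Clearly (3) implies (2). Maps to a compact manifold that are close enough are
homotopic, so (2) implies (1).

Assume (1). To prove (4) we may take $f$ to be regulous. Then $f\circ \nu$ is a
continuous rational map on $V$. By \cite{hir} there is a birational regular map
$\sigma:\tilde V\to V$ from a compact nonsingular variety such that
$f\circ\nu\circ\sigma$ is regular. Since $\sigma_*[\tilde V]=[V]$, the class
$\Gamma(f\circ\nu)$ is the image of $[\tilde V]$ under a regular map. This is (4).

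Assume (4). Let $V\subset X$ be an irreducible algebraic set and
$\nu:\tilde V\to V$ a resolution of singularities. Apply (\ref{bordism.lem}) to
$f\circ\nu$ and then use (\ref{descent.prop}). We get regular maps to $Y$, defined
on Zariski dense open subsets of $\tilde V$, that are uniformly as close to
$f\circ\nu$ as we like. Since $\nu$ is birational, the assumption of
(\ref{glue.prop}) holds. This gives (3).

Now let $X$ be nonsingular. Then (5) is a special case of (4). Conversely, by
(\ref{classes.say}.1), the dual of $\Gamma(f\circ\nu)$ is the pull-back of the dual
of $\Gamma(f)$ by $\nu\times{\rm id}$. So (5) implies (4).

Finally assume that $f$ is $C^k$ and (3) holds. Choose a regulous $C^k$ map
$g:X\to Y$ with $|g-f|<\delta/2$, and polynomial maps $b_j:X\to \R^m$ that converge
to $f$ in the $C^k$ topology. For $j\gg 1$ the $\rho(g,b_j)$ are regulous $C^k$ maps
to $Y$, and they converge in the $C^k$ topology to $\rho(g,f)=f$. \qed
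\end{say}

\end{document}
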